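\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\smallskip}

\begin{document}

\title[Bidomain fronts beyond singularities]{On the propagation of bidomain fronts beyond singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study thin excitation fronts in the bidomain model of the heart, assuming that the mismatch between the two anisotropy ratios is small but fixed.
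We prove Huygens' principle: activation times converge uniformly to the viscosity solution of the bidomain eikonal equation, through collisions of fronts and up to the boundary.
The result covers variable fibers, kinetics of FitzHugh--Nagumo type and unprepared initial data.
Since there is no comparison principle, we use a blow-up argument and a new Liouville theorem for entire fronts.
For the balanced cubic nonlinearity and constant conductivities on a torus, we also prove convergence to the level set flow by anisotropic mean curvature for all time.
\end{abstract}

\maketitle

\section{Introduction}

In the bidomain model, cardiac tissue is described by two electric potentials and a family of slow ionic variables.
If $\eps$ is the ratio of the thickness of an excitation front to the size of the heart, the equations read
\begin{align}
&\eps\partial_t u+f(u,w)-\eps^2\nabla\cdot(\sigma_i\nabla u_i)=0 & \mathrm{in}&~\Omega\times(0,\infty),\label{b1}\\
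&\eps\partial_t u+f(u,w)+\eps^2\nabla\cdot(\sigma_e\nabla u_e)=0 & \mathrm{in}&~\Omega\times(0,\infty),\\
&\partial_t w+g(u,w)=0,\quad u=u_i-u_e & \mathrm{in}&~\Omega\times(0,\infty),\\
&\sigma_i\nabla u_i\cdot n=\sigma_e\nabla u_e\cdot n=0 & \mathrm{on}&~\partial\Omega\times(0,\infty),\\
&u(\cdot,0)=u_0,\quad w(\cdot,0)=0 & \mathrm{in}&~\Omega.\label{b5}
\end{align}
The unknowns are the intra- and extra-cellular potentials $u_{i,e}$, the transmembrane potential $u$ and the ionic variables $w\in\R^m$.
The conductivity matrices $\sigma_{i,e}(x)$ and the kinetics $f,g$ are given, and $n$ is the outer unit normal of $\Omega\subset\R^d$.
See \cite{CPS} for the physiological background.

Well-posedness for fixed $\eps$ is well understood.
The theory in Hilbert spaces is due to P. Colli Franzone and G. Savar\'e \cite{CS}, M. Veneroni \cite{V}, and Y. Bourgault, Y. Coudi\`ere and C. Pierre \cite{BCP}.
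Y. Giga and N. Kajiwara \cite{GK} developed the $L^p$ and $L^\infty$ theory of the bidomain operator, and M. Hieber and J. Pr\"uss \cite{HP} proved maximal regularity.

In applications the main quantity is the time at which each point is activated.
It is commonly computed from an eikonal equation instead of \eqref{b1}--\eqref{b5}.
Eikonal and curvature laws were derived by formal expansions in \cite{CGR}, \cite{K}, \cite{BCP0}, and the $\Gamma$-limit of the associated energy was studied in \cite{ACS}.
Such expansions describe a smooth front.
However, fronts collide, focus and hit the boundary in every heartbeat, so one needs a result which holds beyond singularities.
For a scalar reaction-diffusion equation such results follow from the comparison principle \cite{BBS}, \cite{ESS}, \cite{BSS}, \cite{BS}.
When $\sigma_i$ and $\sigma_e$ are not proportional, the bidomain operator is nonlocal and this principle is lost.
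The loss has real consequences.
Y. Mori and H. Matano \cite{MM} found that planar fronts can be unstable, and zigzag fronts were computed in \cite{MMNS}.

Our goal is to justify both classical limits for all time when the mismatch between $\sigma_i$ and $\sigma_e$ is below a threshold independent of $\eps$.
Theorem \ref{huygens} states that the activation time converges to a Finsler distance from the stimulated region.
Theorem \ref{mcf} states that, in the balanced case, the interface converges to the level set flow by anisotropic mean curvature.
To our knowledge, neither limit has been justified beyond singularities for any pair of non-proportional conductivities.

Let us describe the idea.
We attach to $u$ a companion $v$, which solves a local equation driven by the same excitation current.
The bound $|u-v|\le C\delta$, where $\delta$ is the mismatch, only determines the speed up to $O(\delta)$.
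To get the exact speed we blow up at a point where the activation time touches a test function, and we reflect at the boundary as in \cite{GK}.
A wrong speed produces an entire front which stays on one side of a hyperplane moving at that speed.
We exclude such fronts by an exponentially weighted identity for $v$, whose dissipation is quadratic in the deviation from a planar wave.
The main point is that the nonlocal error is also quadratic in this deviation, with a factor $\delta$, no matter how far the front is from being flat.
In the balanced case the same cancellation gives an integrated form of Modica's inequality \cite{Mo}.

Several ingredients have predecessors.
Exponential weights go back to P. Fife and J. McLeod \cite{FM}, and the inverse of the wave profile was used as an unknown in \cite{BBS}, \cite{BSS}.
Our entire fronts are transition fronts in the spirit of \cite{BH}, \cite{Ha}, and our bound on their width compares two speeds as in A. Zlato\v{s} \cite{Z}.
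The use of directional maximal functions is inspired by H.-M. Nguyen \cite{Ng}.
Passing from a local energy inequality to the level set flow follows T. Ilmanen \cite{I} and L. Ambrosio and H. M. Soner \cite{AS}.
Recent works on other systems without a comparison principle include \cite{RW} on nearly planar fronts and \cite{LT} on Brakke flows.

This paper is organized as follows.
Section 2 contains the assumptions and the main results.
In Section 3 we study entire solutions and state the Liouville theorem, which is proved in Section 4.
In Section 5 we derive Huygens' principle, and in Section 6 we treat motion by curvature.

\section{Front propagation for bidomain equations}

\subsection{Preliminaries, notations and definitions}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded smooth domain.
The matrices $\sigma_{i,e}$ are symmetric and smooth on $\overline\Omega$, with eigenvalues in $[\underline\sigma,\overline\sigma]\subset(0,\infty)$.
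As in \cite{GK} we assume that
\begin{equation}\label{EV}
n(x)\text{ is an eigenvector of }\sigma_i(x)\text{ and of }\sigma_e(x)\text{ for all }x\in\partial\Omega.
\end{equation}
Set $\Sigma=\sigma_i+\sigma_e$, $b=\operatorname{tr}\sigma_i/\operatorname{tr}\Sigma$ and $B=\sigma_i-b\Sigma$.
The \emph{mismatch} is $\delta_\sigma=\max_{\overline\Omega}|B|$.
It vanishes exactly when $\sigma_i$ and $\sigma_e$ are proportional at each point.
The symbol of the bidomain operator is
\[
Q(x,\xi)=\frac{\langle\sigma_i\xi,\xi\rangle\langle\sigma_e\xi,\xi\rangle}{\langle\Sigma\xi,\xi\rangle}
=b(1-b)\langle\Sigma\xi,\xi\rangle+(1-2b)\langle B\xi,\xi\rangle-\frac{\langle B\xi,\xi\rangle^2}{\langle\Sigma\xi,\xi\rangle}.
\]

\begin{definition}
A $\delta$-symbol is a real even function $Q\in C^\infty(\R^d\setminus\{0\})$, homogeneous of degree two, such that $\|Q-1\|_{C^{d+8}(S^{d-1})}\le\delta$.
\end{definition}

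For small $\delta$ such a function is convex, so $\sqrt Q$ is a norm.
For each $x$, a linear change of coordinates turns $Q(x,\cdot)$ into a $C\delta_\sigma$-symbol, where $C=C(d,\underline\sigma,\overline\sigma)$.

We assume that $f,g$ are smooth, that $g(0,0)=0$, and the following.
\begin{itemize}
\item[(A1)] There are an interval $I=[m_-,m_+]$ with $m_-<0$, $m_+>1$, and a compact set $K\ni0$ such that $f(m_-,w)<0<f(m_+,w)$ for $w\in K$. For any continuous $u(t)\in I$, the solution of $w'=-g(u,w)$, $w(0)=0$ stays in $K$.
\item[(A2)] The function $F=-f(\cdot,0)$ has exactly three zeros $0<a<1$ in $I$. Moreover $F'(0)<0$, $F'(a)>0$, $F'(1)<0$ and $\int_0^1F>0$.
\end{itemize}
For example, let $0<a<1/2$ and $g=\gamma_1w-\gamma_2u$ with $\gamma_1,\gamma_2>0$.
Then the FitzHugh--Nagumo model $f=u(u-a)(u-1)+w$ and the Rogers--McCulloch model $f=u(u-a)(u-1)+uw$ are admissible, with $I=[-M,M]$, $K=(\gamma_2/\gamma_1)I$ and large $M$.
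The case $g\equiv0$ is the bidomain Allen--Cahn equation.

Let $c>0$ be the speed of the decreasing wave $U''+cU'+F(U)=0$, $U(-\infty)=1$, $U(\infty)=0$.
We set
\[
H(x,p)=c\sqrt{Q(x,p)},\qquad |y|_x=\max\{p\cdot y\mid H(x,p)\le1\}.
\]
The travel time $\dd(x,y)$ is the infimum of $\int|\dot X|_{X}\,ds$ over Lipschitz paths $X$ in $\overline\Omega$ from $x$ to $y$.

\subsection{Main results}

Let $(u^\eps,w^\eps)$ be the strong solution of \eqref{b1}--\eqref{b5}.
Its activation time at the level $\vartheta$ is $T^\eps_\vartheta(x)=\inf\{t\ge0\mid u^\eps(x,t)\ge\vartheta\}$.

\begin{theorem}[Huygens' principle]\label{huygens}
There is $\delta_0>0$, depending only on $d$, $\underline\sigma$, $\overline\sigma$ and the kinetics, such that the following holds if $\delta_\sigma\le\delta_0$.
Let $u_0\in C^2(\overline\Omega)$ satisfy $0\le u_0\le1$ and $\nabla u_0\cdot n=0$ on $\partial\Omega$.
Assume that $E=\{u_0\ge a\}$ is nonempty and is the closure of $\{u_0>a\}$.
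Set $T(x)=\dd(x,E)$.
Then the solution is global in time for small $\eps$, and as $\eps\to0$:
\begin{itemize}
\item[(i)] $T^\eps_\vartheta\to T$ uniformly on $\overline\Omega$ for each $\vartheta\in(a,1)$;
\item[(ii)] $(u^\eps,w^\eps)\to0$ locally uniformly in $\{(x,t)\mid x\in\overline\Omega,\ 0<t<T(x)\}$;
\item[(iii)] if $g\equiv0$, then $u^\eps\to1$ locally uniformly in $\{(x,t)\mid x\in\overline\Omega,\ t>T(x)\}$.
\end{itemize}
\end{theorem}

The function $T$ is the viscosity solution of the eikonal equation $H(x,\nabla T)=1$ in $\Omega\setminus E$, with $T=0$ on $E$ and the state constraint condition on $\partial\Omega$.

Next let $\sigma_{i,e}$ be constant, $\TT=\R^d/\mathbb Z^d$, $D=-i\nabla$ and $W(u)=u^2(1-u)^2/2$.
The balanced bidomain Allen--Cahn equation and its energy are
\begin{equation}\label{AC}
\partial_tu+Q(D)u=-\eps^{-2}W'(u),\qquad \mathcal E_\eps(u)=\int_\TT\frac\eps2\,u\,Q(D)u+\frac{W(u)}\eps\,dx .
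\end{equation}
With $\Phi=\sqrt Q$, the level set equation of anisotropic mean curvature flow is
\begin{equation}\label{LS}
\partial_t\phi=\mathcal M\phi:=\Phi(\nabla\phi)\,\nabla\cdot\bigl((\nabla\Phi)(\nabla\phi)\bigr).
\end{equation}

\begin{theorem}[Motion by anisotropic mean curvature]\label{mcf}
There is $\delta_0>0$, depending only on $d,\underline\sigma,\overline\sigma$, such that the following holds if $\delta_\sigma\le\delta_0$.
Let $\phi$ be the viscosity solution of \eqref{LS} with initial value $\phi_0\in C(\TT)$.
Let $u^\eps$ solve \eqref{AC} with smooth data $0\le u_0^\eps\le1$ such that $\sup_\eps\mathcal E_\eps(u_0^\eps)<\infty$.
Assume that on each compact subset of $\{\phi_0>0\}$, respectively $\{\phi_0<0\}$, we have $u_0^\eps=1$, respectively $u_0^\eps=0$, for small $\eps$.
Then for every $t\ge0$
\[
u^\eps(\cdot,t)\to1\ \text{ in }L^2(\{\phi(\cdot,t)>0\}),\qquad u^\eps(\cdot,t)\to0\ \text{ in }L^2(\{\phi(\cdot,t)<0\}).
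\]
\end{theorem}

\begin{remark}
{\rm (i)} The mismatch does not tend to zero with $\eps$.
The limit laws contain the full symbol $Q$, which is not a quadratic form where $B\ne0$.
The threshold $\delta_0$ is independent of $\Omega$, of the data and of the derivatives of $\sigma_{i,e}$. \\
{\rm (ii)} Some restriction is needed.
Planar waves have speed $c\sqrt Q$, and these are not the Huygens speeds of any norm when $Q$ is not convex.
Even for convex $Q$, planar waves can be unstable for suitable $F$ {\rm\cite{MM}}. \\
{\rm (iii)} Our $\delta_0$ is not explicit, and we do not claim that it covers measured conductivities.
Large mismatch and curvature flow with a driving force are not treated here.
\end{remark}

\section{Entire solutions}

In Sections 3 and 4, $Q$ is a $\delta$-symbol with small $\delta$, $H=c\sqrt Q$, and $|\cdot|_Q$ is the norm dual to $H$.
Constants $C$ depend only on $d$ and the kinetics, and in Section 4 also on the width $L$.
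We write $x=(x',x_d)$, $\nabla'=\nabla_{x'}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$.
The indices $j,l$ run from $1$ to $d-1$.

\subsection{Kernel estimates}

We call $Q$ \emph{normalized} if $Q(e_d)=1$ and $\nabla Q(e_d)=2e_d$.
Given $\nu$ with $Q(\nu)=1$, we can change coordinates linearly so that $\frac12\nabla^2Q(\nu)$ becomes the identity and $\nu$ becomes $e_d$.
Then $Q$ becomes a normalized $C\delta$-symbol.
Let $P_t$ be the kernel of $e^{-tQ(D)}$ and let $P_t^0$ be the heat kernel.

\begin{lemma}\label{kernel}
We have $|P_t-P_t^0|+\sqrt t\,|\nabla(P_t-P_t^0)|\le C\delta t(\sqrt t+|y|)^{-d-2}$.
In particular $\|P_t\|_{L^1}\le1+C\delta$.
If $Q$ is normalized, then
\begin{equation}\label{taylor}
Q(\xi)=|\xi|^2+\sum_{j,l}\xi_j\xi_lm_{jl}(\xi),
\end{equation}
where $m_{jl}$ is even, homogeneous of degree zero and $O(\delta)$ in $C^{d+4}(S^{d-1})$.
Moreover
\[
P_t-P_t^0=\sum_j\partial_jS_{j,t},\qquad |S_{j,t}(y)|\le C\delta t(\sqrt t+|y|)^{-d-1},
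\]
and both $P_t-P_t^0$ and $S_{j,t}$ have integral zero in $y'$ for each $y_d$.
\end{lemma}

\begin{proof}
By scaling let $t=1$.
Suppose that a symbol $s$ satisfies $|\partial^\alpha s|\le|\xi|^{N-|\alpha|}e^{-|\xi|^2/4}$ for $|\alpha|\le d+4$, where $N\in\{1,2\}$.
A dyadic decomposition shows that its kernel is $O(\langle y\rangle^{-d-N})$.
With $N=2$ this gives the first estimate.
Formula \eqref{taylor} is Taylor's formula near $\pm e_d$, and elsewhere we divide by $|\xi'|^2$.
Finally, let $S_{j,1}$ have the symbol $i\sum_l\xi_lm_{jl}\int_0^1e^{-(1-r)|\xi|^2-rQ}dr$ and use $N=1$.
The symbols of $S_{j,1}$ and $P_1-P_1^0$ vanish for $\xi'=0$, which gives the last assertion.
\end{proof}

The operator $Q(D)$ is bounded from $W^{4,1}$ to $L^1$, so it acts on bounded functions by duality.
If $u$ is bounded and continuous and $\partial_tu+Q(D)u=\varphi\in L^\infty$, then for $\Lambda>0$
\begin{equation}\label{duhamel}
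u(t)=e^{-\Lambda(t-t_0)}P_{t-t_0}*u(t_0)+\int_{t_0}^te^{-\Lambda(t-s)}P_{t-s}*(\Lambda u+\varphi)(s)\,ds.
\end{equation}
An \emph{entire solution with forcing} $\mathsf e\in L^\infty$ is a continuous function $u:\R^d\times\R\to I$ with
$\partial_tu+Q(D)u=F(u)+\mathsf e$.
For such solutions we may take $t_0=-\infty$ in \eqref{duhamel}.

\subsection{Rough propagation estimates}

We recall two facts about the local equation
\begin{equation}\label{nagumo}
\partial_tv=\Delta v+F(v).
\end{equation}
First, there is a continuous compactly supported $v_*$ with $0\le v_*<1$ whose solution tends to $1$ uniformly on $\{|x|\le c_1t\}$ as $t\to\infty$, for each $c_1<c$ \cite{AW}.
We fix $0<\theta<\min(a,1-a)/10$ with the following two properties.
Every entire solution $0\le v\le1$ of \eqref{nagumo} with $v(0,0)\ge1-\theta$ satisfies $v(\cdot,0)\ge v_*$; this is possible by compactness and the strong maximum principle.
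Also, $|F'(s)-F'(s_0)|\le|F'(s_0)|/4$ whenever $s_0\in\{0,1\}$ and $|s-s_0|\le5\theta$.

Second, there is $\kappa_1\in(0,1)$ such that for $|\kappa|\le\kappa_1$ the function $F+\kappa$ is bistable, with stable zeros $a_0^\kappa,a_1^\kappa$ within $\theta/2$ of $0,1$.
It has a decreasing wave $U_\kappa$ with $U_\kappa(0)=1/2$.
The wave and its speed $c_\kappa$ depend continuously on $\kappa$, and $c_\kappa$, $a_0^\kappa$, $a_1^\kappa$ are strictly increasing; see \cite{FM}, \cite{BSS}.

Choose a bistable $\hat F\le F$ which equals $F$ up to $1-\theta$ and whose upper zero lies in $(1-\theta,1)$.
Comparison of the trajectories in the phase plane shows that its wave speed $\hat c$ is less than $c$.
We fix $\gamma\in(0,1/4)$ such that
\[
\hat c<(1-2\gamma)c,\qquad c_{-\kappa_1}\le(1-\gamma)c,\qquad(1+\gamma)c\le c_{\kappa_1}.
\]

\begin{lemma}\label{rough}
There are $\tau\ge1$ and $\delta_1,\mu_1>0$ such that, if $\delta\le\delta_1$, every entire solution with $\|\mathsf e\|_\infty\le\mu_1$ has the following properties.
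\begin{itemize}
\item[(R0)] $-\theta<u<1+\theta$.
\item[(R1)] If $u(0,0)\ge1-\theta$, then $u(y,s)>1-\theta$ for $\tau/2\le s\le\tau$ and $|y|_Q\le(1-\gamma)s$.
\item[(R2)] If $u(0,0)\ge\theta$, then $u(y,-\tau)>\theta$ for some $y$ with $|y|_Q<(1+\gamma)\tau$.
\item[(R3)] If in addition $u\le1-\theta$ on $\{|y|_Q\le2\tau\}\times[-\tau,0]$, then in {\rm(R2)} we can take $|y|_Q<(1-2\gamma)\tau$.
\item[(R4)] If $s_0\in\{0,1\}$ and $|u-s_0|\le\theta$ everywhere, then $|u-s_0|\le C\|\mathsf e\|_\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Formula \eqref{duhamel} with $\Lambda=|F'(s_0)|$ gives $\|u-s_0\|_\infty\le\frac12\|u-s_0\|_\infty+C\|\mathsf e\|_\infty$, which is (R4).
By \eqref{duhamel} and Lemma \ref{kernel}, a sequence of entire solutions with $\delta\to0$ and $\|\mathsf e\|_\infty\to0$ has a subsequence converging locally uniformly to an entire solution $v$ of \eqref{nagumo} with values in $I$.
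Comparison with the ordinary differential equation gives $0\le v\le1$.
Also $|y|_Q\to|y|/c$.
Arguing by contradiction, we get (R0), and (R1) for any large $\tau$.

In the same way (R2) and (R3) follow from the claim below, applied to $F$ and to $\hat F$.
Let $\tilde F$ be one of these functions, with upper zero $\tilde a$ and speed $\tilde c$, and let $c_2>\max(\tilde c,0)$.
\emph{For large $\tau$, a solution $0\le v\le\tilde a$ of $\partial_tv=\Delta v+\tilde F(v)$ on $\{|x|\le c_2\tau\}\times[-\tau,0]$ with $v(\cdot,-\tau)\le\theta$ satisfies $v(0,0)<\theta$.}

Take $\kappa>0$ so small that the wave $\tilde U$ of $\tilde F+\kappa$ has $\tilde U(\infty)<\theta$ and speed less than some $c_3\in(0,c_2)$.
Since $\theta<a$, there are $s_1,R_0$ independent of $\tau$ such that $v(x,s_1-\tau)\le\tilde U(\infty)$ for $|x|\le c_2\tau-R_0$.
Set
\[
\bar v=\tilde U\bigl(c_2\tau-R_1-c_3(t+\tau)-\langle x\rangle\bigr),
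\]
where $R_1$ is so large that $\bar v\ge\tilde a$ for $|x|\ge c_2\tau-R_0$.
Then $\partial_t\bar v-\Delta\bar v-\tilde F(\bar v)\ge\kappa-C(|\tilde U'|+|\tilde U''|)/\langle x\rangle$.
This is positive for large $\tau$, because $\langle x\rangle$ and the argument of $\tilde U$ add up to at least $(c_2-c_3)\tau-R_1$.
Hence $v(0,0)\le\bar v(0,0)<\theta$.
\end{proof}

By iteration, (R1) holds for all $s\ge\tau/2$.

\subsection{A Liouville theorem}

\begin{definition}
An entire solution with $\mathsf e=0$ is a front of width $L$ with arrival time $\cT:\R^d\to\R$ if
$u(x,t)\le\theta$ for $t\le\cT(x)-L$ and $u(x,t)\ge1-\theta$ for $t\ge\cT(x)+L$.
\end{definition}

No flatness or monotonicity is required, and several sheets may collide.

\begin{theorem}[Liouville theorem]\label{liouville}
For each $L\ge1$ there is $\delta_2\in(0,\delta_1]$ such that the following holds for $\delta\le\delta_2$, every front of width $L$ and every $p\in\R^d$.
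\begin{itemize}
\item[(i)] If $\cT(x)-p\cdot x$ is bounded from below, then $H(p)\ge1$.
\item[(ii)] If $\cT(x)-p\cdot x$ is bounded from above, then $H(p)\le1$.
\end{itemize}
\end{theorem}

\section{Proof of the Liouville theorem}

We argue by contradiction in five steps.
The nonlocal error is estimated in Step 3 and absorbed in Steps 4 and 5.

\step{Step 1 (Normalization)}

In case (i), iteration of (R2) gives points $y_N$ with $|y_N|_Q\le(1+\gamma)N\tau$ and $\cT(y_N)\le-N\tau+O(1)$.
Hence $H(p)\ge1/(1+\gamma)$.
In case (ii), (R1) gives $\cT(0)\le\cT(y)+|y|_Q/(1-\gamma)+C$ for all $y$.
Hence $H(p)\le1/(1-\gamma)$.
So if the conclusion fails, then $c':=c/H(p)$ equals $c_\kappa$ for some $0<|\kappa|\le\kappa_1$, with $\kappa>0$ in case (i) and $\kappa<0$ in case (ii).
After a change of coordinates, $Q$ is normalized and $p=e_d/c'$.
Constants $C$ do not depend on $\kappa$, while constants $C_\kappa$ may.

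Choose $\beta>0$ and a smooth nondecreasing function $k$, equal to $0$ on $(-\infty,4\theta]$ and to a constant $k_1$ on $[1-4\theta,\infty)$, such that $F_0=F-k$ satisfies
\begin{equation}\label{split}
-\Lambda\le F_0'\le-\beta\quad\text{on }[-\theta,1+\theta]
\end{equation}
for some $\Lambda\ge2$.
Set $N(u)=F(u)+\Lambda u$.
We use the space-time kernels
\[
\cG=e^{-\Lambda t}P_t,\qquad\cG_0=e^{-\Lambda t}P^0_t,\qquad\mathcal S_j=e^{-\Lambda t}S_{j,t},\qquad\Gamma=e^{-\beta t}P^0_t,
\]
extended by zero for $t<0$.
Then $u=\cG*N(u)$.
Since $\nabla\cG\in L^1$, this identity and the equation show that each derivative of $u$ is bounded by a constant $C$.

We regularize the arrival time and introduce a height $h$ and a vector field $Z$ by
\[
\sT(x)=\int_\R\Bigl(1_{\{t>0\}}-\frac{k(u(x,t))}{k_1}\Bigr)dt,\qquad h=x_d-c'\sT,\qquad Z=\nabla+\frac{e_d}{c'}\partial_t.
\]
The field $Z$ annihilates functions of $x_d-c't$.
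We have $|\sT-\cT|\le L$, and by uniform continuity of $u$ we may differentiate under the integral.
Since $\int k'(u)\partial_tu\,dt=k_1$,
\begin{equation}\label{gradh}
\nabla h=\frac{c'}{k_1}\int_\R k'(u)Zu\,dt,\qquad|\nabla h|+|\nabla\sT|\le C.
\end{equation}
Our assumption says that $\kappa h$ is bounded from above.
We call $\Xi=\{|t-\sT(x)|\le2L\}$ the strip.

\step{Step 2 (The local companion)}

By \eqref{split}, the map $v\mapsto\cG_0*(F_0(v)+\Lambda v+k(u))$ is a contraction on continuous functions with values in $[0,1]$.
Let $v$ be its fixed point and set $z=u-v$.
The derivatives of $v$ are bounded, and
\begin{equation}\label{veq}
\partial_tv-\Delta v=F(v)+\mathsf kz,\qquad\mathsf k=\int_0^1k'(v+sz)\,ds.
\end{equation}
With $\alpha=-\int_0^1F_0'(v+sz)\,ds\in[\beta,\Lambda]$ we have
\begin{equation}\label{zeq}
z-\cG_0*((\Lambda-\alpha)z)=(\cG-\cG_0)*N(u)=\sum_j\partial_j\bigl(\mathcal S_j*N(u)\bigr).
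\end{equation}
Let $\mathcal R$ be the inverse in $L^\infty$ of the operator on the left.
Its Neumann series gives
\begin{equation}\label{neumann}
|\mathcal R\varphi|\le|\varphi|+\Lambda\Gamma*|\varphi|,\qquad|\mathcal R(\cG_0*\varphi)|\le\Gamma*|\varphi|.
\end{equation}
Thus $|z|\le C\delta\le\theta/2$.
Let $0\le\chi\le1$ be smooth, supported in $[2\theta,1-2\theta]$ and equal to one on $[3\theta,1-3\theta]$.
Then $\{2\theta\le v\le1-2\theta\}\subset\Xi$, and $\chi(v)=1$ wherever $k'(u)\ne0$ or $\mathsf k\neq0$.
Furthermore, \eqref{split} gives $v\le\Gamma*k(u)$ and $1-v\le\Gamma*(k_1-k(u))$.
Since $\sT$ is Lipschitz,
\begin{equation}\label{tails}
v\to0\ \text{ as }t-\sT(x)\to-\infty,\qquad v\to1\ \text{ as }t-\sT(x)\to\infty,
\end{equation}
uniformly in $x$.

Write $U=U_\kappa$ and define $\mathsf p>0$ on $(a_0^\kappa,a_1^\kappa)$ by $U'=-\mathsf p(U)$.
Set $\mathsf p=0$ elsewhere.
Then
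\begin{equation}\label{peq}
\mathsf p\mathsf p'-c'\mathsf p+F+\kappa=0\quad\text{on }(a_0^\kappa,a_1^\kappa).
\end{equation}
The function $U''/U'=-\mathsf p'(U)$ solves the Riccati equation $\psi'=-\psi^2-c'\psi-F'(U)$ on the whole line.
Hence $|\mathsf p'|\le C_0$ with $C_0$ independent of $\kappa$.
We set
\[
\lambda=(C_0+2c+1)\operatorname{sign}\kappa,\qquad\eta=e^{-\rho\langle x\rangle}\quad(0<\rho\le1),\qquad\omega=(\eta e^{\lambda h})^{1/2}.
\]
Then $|\nabla\omega|\le C\omega$, and $\omega\in L^2(\R^d)$ because $\lambda h$ is bounded from above.
No constant below depends on $\rho$.

\step{Step 3 (Estimate of the nonlocal error)}

For a function of $(x,t)$ let $\|\varphi\|^2=\iint\omega(x)^2|\varphi|^2dxdt$.
Let $\|\varphi\|_R$ be the same norm over $\{|t-\sT(x)|\le R\}$.
We define
\[
\cN=\|\omega\|_{L^2(\R^d)},\quad\cD=\|k'(u)Zu\|+\rho\cN,\quad[\varphi]=\sup_{R\ge1}R^{-1/2}\|\varphi\|_R+\cD\|\varphi\|_\infty.
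\]
The number $\cD$ is finite, and by \eqref{gradh}
\begin{equation}\label{omega}
\|\nabla\omega\|_{L^2}+\|\omega\nabla h\|_{L^2}\le C\cD.
\end{equation}
In particular $\|\omega-\omega(\cdot-y)\|_{L^2}\le C|y|\cD$.
The inequality $\omega(x)\le\omega(x-y)+|\omega(x)-\omega(x-y)|$ now has two consequences.
First, since $\sT$ is Lipschitz,
\begin{equation}\label{shift}
[\varphi(\cdot-y,\cdot-s)]\le C(1+|y|+|s|)[\varphi].
\end{equation}
Second, let $\Pi$ denote any kernel $\Pi\ge0$ with $\iint(1+|y|)\Pi\,dyds\le C$.
Then Minkowski's inequality gives
\begin{equation}\label{conv}
\|\Pi*\varphi\|\le C\|\varphi\|+C\cD\sup_x\|\varphi(x,\cdot)\|_{L^2(\R)}.
\end{equation}

We apply $Z$ to the integral equations for $u$ and $v$ and obtain
\begin{align*}
Zu&=\cG*\bigl((\Lambda+F_0'(u))Zu+k'(u)Zu\bigr),\\
Zv&=\cG_0*\bigl((\Lambda+F_0'(v))Zv+k'(u)Zu\bigr),\\
Zz&=\cG_0*\bigl((\Lambda+F_0'(v))Zz+(F_0'(u)-F_0'(v))Zu\bigr)+(\cG-\cG_0)*(N'(u)Zu).
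\end{align*}
By Lemma \ref{kernel}, $|\cG|$, $|\nabla\cG_0|$ and $\delta^{-1}|\cG-\cG_0|$ are kernels of type $\Pi$, and $(\Lambda-\beta)\|\cG\|_{L^1}\le1-\beta/(2\Lambda)$.
Summing Neumann series, we see that $|Zu|+|Zv|+|\nabla Zv|+\delta^{-1}|Zz|\le\Pi*|k'(u)Zu|$.
Since $k'(u)Zu$ is bounded and supported in $\Xi$, \eqref{conv} yields
\begin{equation}\label{Zest}
\|Zu\|+\|Zv\|+\|\nabla Zv\|\le C\cD,\qquad\|Zz\|\le C\delta\cD.
\end{equation}

The bound on $\mathcal S_j$ just fails to give a first moment.
The next lemma compensates for this by using that the front has codimension one.

\begin{lemma}\label{key}
Let $S\in L^1(\R^d\times(0,\infty))$ satisfy $|S(y,s)|\le e^{-s}|y|^{-d}(1+|y|)^{-1}$ and $\int S\,dy'=0$.
Then $\|S*\varphi\|_R\le CR^{1/2}(\|Z\varphi\|+\cD\|\varphi\|_\infty)$ for $R\ge1$ and bounded $\varphi\in C^1$.
\end{lemma}

\begin{proof}
By the cancellation in $y'$,
\begin{equation}\label{diff}
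S*\varphi(x,t)=\iint S(y,s)\bigl\{\varphi(x-y,t-s)-\varphi(x,t-s+y_d/c')\bigr\}dyds.
\end{equation}
For a unit vector $e$, let $\ell(x,e)\in(0,\infty]$ be the supremum of all $\ell$ such that $\omega\ge\omega(x)/2$ and $|h-h(x)|\le1$ on the segment from $x$ to $x-\ell e$.
If $\ell(x,e)$ is finite, then the integral of $|\nabla\omega|+\omega|\nabla h|$ over the maximal segment is at least $\omega(x)/2$.
So $\omega(x)/\ell(x,e)$ is at most twice the maximal function of $|\nabla\omega|+\omega|\nabla h|$ in the direction $-e$.
By the one-dimensional maximal theorem and \eqref{omega}, $\|\omega/\ell(\cdot,e)\|_{L^2}\le C\cD$.
The part of \eqref{diff} with $|y|>\ell(x,y/|y|)$ is at most $C\|\varphi\|_\infty\int_{S^{d-1}}\ell(x,e)^{-1}de$.
Its norm $\|\cdot\|_R$ is therefore at most $CR^{1/2}\cD\|\varphi\|_\infty$.

For the remaining $y$ we write the braces in \eqref{diff} as $-\int_0^1y\cdot Z\varphi(\tilde x,\tilde t)\,dr$, where
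\[
\tilde x=x-ry,\qquad\tilde t=t-s+(1-r)y_d/c'.
\]
Here $\omega(x)\le2\omega(\tilde x)$ and $|h(\tilde x)-h(x)|\le1$.
Thus $|t-\sT(x)|\le R$ implies $|\tilde t-\sT(\tilde x)-(y_d/c'-s)|\le R+1/c'$.
Let $J(\varsigma)$ be the norm $\|Z\varphi\|$ taken over $\{|t-\sT(x)-\varsigma|\le R+1/c'\}$.
Then $\int_\R J^2\le CR\|Z\varphi\|^2$.
By Minkowski's inequality the norm of the remaining part is at most
\[
2\int_0^\infty e^{-s}\int_\R J(y_d/c'-s)\Bigl(\int_{\R^{d-1}}\frac{dy'}{|y|^{d-1}(1+|y|)}\Bigr)dy_d\,ds.
\]
The inner integral is at most $C\log(2+|y_d|^{-1})/(1+|y_d|)$, which belongs to $L^2(\R)$.
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

By Lemma \ref{kernel}, the kernels $\cG-\cG_0$ and $\mathcal S_j$ divided by $C\delta$ satisfy the hypotheses of Lemma \ref{key} and have $L^1$ norm at most one.
Set $z_j=\mathcal R(\mathcal S_j*N(u))$.
Lemma \ref{key} together with \eqref{neumann}, \eqref{shift} and \eqref{Zest} gives
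\begin{equation}\label{zest}
[z]+\sum_j[z_j]\le C\delta\cD.
\end{equation}
Differentiating the equation of $z_j$ and comparing with \eqref{zeq}, we find
\[
z=\sum_j\partial_jz_j+\tilde z,\qquad|\tilde z|\le\sum_j\Gamma*(|\partial_j\alpha||z_j|).
\]
Since $|\partial_j\alpha|\le C(|Zu|+|Zv|)$, we have $[\partial_j\alpha]\le C\cD$.
The Cauchy--Schwarz inequality and \eqref{shift} give
\[
\iint_\Xi\omega^2|\tilde z|\le C\sum_j[\partial_j\alpha][z_j]\iint(1+|y|+s)^2\Gamma\,dyds\le C\delta\cD^2.
\]
Now let $\psi$ be smooth and supported in $\Xi$.
Integrating by parts in $x'$, we conclude that
\begin{equation}\label{quad}
|\psi|\le C\omega^2,\quad|\nabla'\psi|\le C\omega^2(\rho+|Zu|+|Zv|)\quad\Longrightarrow\quad\Bigl|\iint\psi z\Bigr|\le C\delta\cD^2.
\end{equation}

\step{Step 4 (A dissipation identity)}

Set $Y=\nabla v+\mathsf p(v)e_d$.
Where $a_0^\kappa<v<a_1^\kappa$, \eqref{veq} and \eqref{peq} give
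\begin{equation}\label{Yeq}
c'Z_dv=\nabla\cdot Y+(c'-\mathsf p'(v))Y_d-\kappa+\mathsf kz.
\end{equation}
If $\kappa>0$, then $0<a_0^\kappa$ and $1<a_1^\kappa$, and we define $G$ on $[0,1]$ by
\[
G(U(r))=\int_r^\infty e^{(c'-\lambda)s}U'(s)^2ds,\qquad G=0\ \text{ on }[0,a_0^\kappa].
\]
If $\kappa<0$, we integrate over $(-\infty,r)$ instead and set $G=0$ on $[a_1^\kappa,1]$.
In both cases
\[
G'(U(r))=(\operatorname{sign}\kappa)\,e^{(c'-\lambda)r}\mathsf p(U(r)),\qquad\mathsf pG''=(\lambda-c'+\mathsf p')G'.
\]
By the choice of $\lambda$, $G$ is convex and of class $C^2$ on $[0,1]$, $\mathsf pG'$ is of class $C^1$, and $\kappa G'\ge0$.
On $[2\theta,1-2\theta]$ both $|G'|$ and $G''$ lie between $1/C$ and $C$.

Set $\phi=e^{\lambda(x_d-c't)}$, so that $Z_d\phi=0$.
Since $\nabla v=Y-\mathsf pe_d$ and $\lambda G'-\mathsf pG''=(c'-\mathsf p')G'$, multiplication of \eqref{Yeq} by $\phi G'(v)$ gives
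\begin{equation}\label{identity}
c'Z_d(\phi G)-\nabla\cdot(\phi G'Y)+\phi G''|Y|^2+\kappa\phi G'=\phi G'\mathsf kz.
\end{equation}
This holds everywhere, because all terms vanish where $v\notin(a_0^\kappa,a_1^\kappa)$.

By \eqref{tails}, $G(v)$ vanishes unless $\lambda(t-\sT(x))\ge-C_\kappa$.
Since $\eta\phi=\omega^2e^{-\lambda c'(t-\sT)}$, we get $\int\eta\phi(G+|G'|+G'')\,dt\le C_\kappa\omega^2$.
So we may multiply \eqref{identity} by $\eta$ and integrate over $\R^{d+1}$.
The first two terms contribute at most $C_\kappa\rho\cN^2$, as $|\nabla\eta|\le\rho\eta$.
On $\Xi$ the weight $\eta\phi$ is comparable to $\omega^2$.
For each $x$ the function $v(x,\cdot)$ spends a time at least $1/C$ in $[2\theta,1-2\theta]$.
Finally, \eqref{quad} applies to $\psi=\eta\phi G'(v)\mathsf k$, since $\nabla'\phi=0$.
With $\cY=\|1_{\{2\theta\le v\le1-2\theta\}}Y\|$ we obtain
\begin{equation}\label{dissip}
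\cY^2+|\kappa|\cN^2\le C\delta\cD^2+C_\kappa\rho\cN^2.
\end{equation}

\step{Step 5 (Absorption)}

We multiply \eqref{Yeq} by $\omega^2\chi(v)^2Z_dv$ and integrate the divergence by parts.
Using $|\nabla\omega|\le C\omega$, $|\nabla v|\le C$, \eqref{Zest} and \eqref{zest}, we get
\[
\|\chi(v)Z_dv\|^2\le C\cD(\cY+|\kappa|\cN+\delta\cD).
\]
The other components satisfy $Z_jv=Y_j$.
Moreover $\cD\le C\|\chi(v)Zv\|+C\|Zz\|+\rho\cN$.
For small $\delta$ it follows that $\cD^2\le C(\cY^2+\kappa^2\cN^2+\rho^2\cN^2)$.
We insert this into \eqref{dissip} and choose $\delta_2$ so small that the terms $C\delta\cY^2$ and $C\delta\kappa^2\cN^2$ are absorbed.
This choice does not depend on $\kappa$.
The result is $|\kappa|\le C_\kappa\rho$ for all $\rho\in(0,1]$, which contradicts $\kappa\ne0$.
Theorem \ref{liouville} is proved. \qed

\section{Huygens' principle}

In this section constants $C'$ may depend on $\Omega$, $\sigma_{i,e}$ and $u_0$, but not on $\eps$.
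Constants $C$ depend only on $d,\underline\sigma,\overline\sigma$ and the kinetics.
The conclusions of Lemma \ref{rough} and Theorem \ref{liouville} are invariant under linear changes of coordinates.
So for small $\delta_0$ they hold for every $Q(x_0,\cdot)$, with $L=8\tau$.

\subsection{Blow-up limits}

Let $A_{i,e}=-\nabla\cdot(\sigma_{i,e}\nabla\,\cdot\,)$ with the Neumann condition, and let $P_{av}$ subtract the mean value.
As in \cite{BCP}, \cite{GK}, the equations for the potentials are equivalent to
\[
\eps\partial_tu+\eps^2Au+f(u,w)=0,\qquad u_e=\mathcal Ku:=-(A_i+A_e)^{-1}A_iP_{av}u,
\]
where $A=A_i(A_i+A_e)^{-1}A_eP_{av}$.
For $1<q<\infty$ the operator $A$, with domain $\{u\in W^{2,q}(\Omega)\mid\nabla u\cdot n=0\}$, has maximal $L^q$-regularity on bounded time intervals \cite{HP}.
Fix $q>d+2$.
The contraction principle gives a unique solution with $u\in W^{2,1}_q$ and continuous $w,\partial_tw$.
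It can be continued as long as it stays bounded.

The operator $\mathcal K$ is bounded in $L^2(\Omega)$, since its adjoint $-A_i(A_i+A_e)^{-1}P_{av}$ is bounded.
Moreover
\begin{equation}\label{BMO}
\inf_{s\in\R}\|\mathcal Ku-s\|_{L^2(\Omega\cap B(x,r))}\le C'r^{d/2}\|u\|_\infty\qquad(x\in\overline\Omega,\ r>0).
\end{equation}
To see this for small $r$, split $u$ into its restrictions to $B(x,4r)$ and to dyadic annuli around this ball.
The first piece is handled by the $L^2$ bound.
If $\tilde u$ is the piece on the annulus of inner radius $R$, then $\mathcal K\tilde u$ solves the homogeneous Neumann problem for $\nabla\cdot(\Sigma\nabla\,\cdot\,)$ in $\Omega\cap B(x,R)$.
Hence $|\nabla\mathcal K\tilde u|\le C'R^{-1-d/2}\|\mathcal K\tilde u\|_{L^2}\le C'\|u\|_\infty/R$ in $\Omega\cap B(x,R/2)$.
Summing over $R$ gives \eqref{BMO}.

\begin{lemma}\label{blowup}
Let $\delta_0$ be small, $\eps\to0$, $x_\eps\to x_0$ in $\overline\Omega$ and $t_\eps\ge0$.
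Consider the functions $u^\eps(x_\eps+\eps y,t_\eps+\eps s)$, from the initial time for as long as $u^\eps$ has taken values only in $I$.
Along a subsequence their spatial domains converge to $\R^d$ or to a half space with normal $n(x_0)$, and the functions converge locally uniformly.
The limit, evenly reflected in the second case, solves
\[
\partial_su+Q(x_0,D)u=-\bar f\quad\text{in }\R^d,
\]
where $\bar f$ is the correspondingly reflected weak$*$ limit of $f(u^\eps,w^\eps)$.
\end{lemma}

\begin{proof}
By (A1), $f(u^\eps,w^\eps)$ is bounded.
We use the variables $(y,s)$.
For small $\eps$ the coefficients are almost constant and the boundary is almost flat on balls of radius $3$.
So the local elliptic and parabolic $L^q$ estimates for the Neumann problem hold with constants $C$.
Let $B_1\subset B_2\subset B_3$ be concentric balls intersected with the domain, let $b_0$ be the value of $b$ at the center, and set $\zeta=u_e+b_0u$.
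By \eqref{EV}, $u$ and $\zeta$ satisfy the Neumann condition, and
\begin{align*}
\nabla\cdot(\Sigma\nabla\zeta)&=-\nabla\cdot((\sigma_i-b_0\Sigma)\nabla u),\\
\partial_su-(1-b_0)\nabla\cdot(\sigma_i\nabla u)&=\nabla\cdot(\sigma_i\nabla\zeta)-f.
\end{align*}
The first equation and \eqref{BMO} give, at almost every time,
\[
\|\nabla\zeta\|_{W^{1,q}(B_2)}\le(C\delta_0+C'\eps)\|u\|_{W^{2,q}(B_3)}+C'.
\]
Let $J$ be a time interval of length at most $2$.
If $J$ starts at the initial time, set $\psi=1$.
Otherwise let $|J|=2$ and let $\psi(s)$ be a cut-off vanishing at the left end and equal to one on the right half.
The second equation gives
\[
\|\psi u\|_{W^{2,1}_q(B_1\times J)}\le(C\delta_0+C'\eps)\|\psi u\|_{W^{2,1}_q(B_3\times J)}+C'.
\]
We take the supremum over all centers and absorb the first term on the right.
This gives a uniform local $W^{2,1}_q$ bound, hence compactness.

We subtract from $u_e$ its mean over the unit ball at each time.
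By \eqref{BMO} a subsequence converges weakly, and the $L^2$ average of the limit over a ball of radius $R$ is $O(\log R)$.
The limit solves the system with coefficients frozen at $x_0$.
By \eqref{EV} these matrices commute with the reflection, so the even extensions solve it in $\R^d$.
The Fourier transform shows that $\nabla\cdot(\sigma_i(x_0)\nabla u_i)+Q(x_0,D)u$ vanishes on Schwartz functions with spectrum away from the origin.
On the part of a Schwartz function with frequencies $|\xi|\le1/R$, cut off smoothly, its value is $O(R^{-2}\log R)$.
So it vanishes identically.
\end{proof}

We claim that for small $\eps$ the function $u^\eps$ never reaches $\partial I$, so that the solution is global.
Otherwise we blow up at a first such point.
Let $\bar m$ be the midpoint of $I$ and let $\Lambda>\max_{I\times K}|\partial_uf|$.
By (A1) there is $r_0<|I|/2$, depending only on the kinetics, such that $|u_0-\bar m|\le r_0$ and $|\Lambda(u-\bar m)-f(u,w)|\le\Lambda r_0$ on $I\times K$.
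Then \eqref{duhamel} gives $|I|/2=|u(0,0)-\bar m|\le(1+C\delta_0)r_0$ for the limit.
This is false for small $\delta_0$.

In particular $|\partial_tw^\eps|\le C$.
A blow-up limit with $t_\eps=0$ therefore has $-\bar f=F(u)$ and constant initial value.
By \eqref{duhamel} and Gronwall's inequality it is the solution of $u'=F(u)$.
Let $\mathsf u(s;x)$ be the solution of this equation with initial value $u_0(x)$.
By a diagonal argument there is $r_\eps\to0$ such that $r_\eps/\eps\to\infty$ and
\begin{equation}\label{layer}
\sup\bigl\{|u^\eps(x,t)-\mathsf u(t/\eps;x)|\bigm|x\in\overline\Omega,\ 0\le t\le2r_\eps\bigr\}\to0.
\end{equation}

\subsection{The width of the activation front}

Set $T^\eps(x)=\inf\{t\ge r_\eps\mid u^\eps(x,t)\ge1-\theta\}$.
Choose $\mu_2>0$ such that $|f(u,w)-f(u,0)|\le\mu_1$ for $u\in I$ and $|w|\le\mu_2$.
We call $(x,t)$ \emph{regular} if $t\ge r_\eps$ and $|w^\eps|\le\mu_2$ in its $r_\eps$-neighborhood.
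There is $t_1>0$ such that all points with $r_\eps\le t\le t_1$ are regular for small $\eps$.

Blow-up limits at regular points are entire solutions with $\|\mathsf e\|_\infty\le\mu_1$, and $\dd/\eps$ converges to the distance of $|\cdot|_{x_0}$.
Reflecting a point into the half space does not increase its distance from the origin.
Hence, arguing by contradiction, we obtain the following at every regular point $(x,t)$ for small $\eps$.
\begin{itemize}
\item[(R1$'$)] If $u^\eps(x,t)\ge1-\theta$, then $u^\eps(y,t+\eps s)>1-\theta$ for $\tau/2\le s\le\tau$ and $\dd(x,y)\le(1-\gamma)\eps s$.
\item[(R2$'$)] If $u^\eps(x,t)\ge\theta$, then $u^\eps(y,t-\eps\tau)>\theta$ for some $y$ with $\dd(x,y)\le(1+\gamma)\eps\tau$.
\item[(R3$'$)] If in addition $u^\eps\le1-\theta$ on $\{\dd(x,\cdot)\le3\eps\tau\}\times[t-\eps\tau,t]$, then we can take $\dd(x,y)\le(1-2\gamma)\eps\tau$.
\end{itemize}
Iterating (R2$'$) down to a time in $[r_\eps,2r_\eps]$ and using \eqref{layer}, we see that
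\begin{equation}\label{early}
r_\eps\le t\le t_1,\quad u^\eps(x,t)\ge\theta\quad\Longrightarrow\quad T(x)\le2t+o(1).
\end{equation}

\begin{lemma}\label{width}
For small $\eps$ the functions $T^\eps$ are uniformly bounded, they tend to zero on $E$, and
\begin{equation}\label{lip}
T^\eps(y)\le T^\eps(x)+\max\Bigl(\frac{\dd(x,y)}{1-\gamma},\frac{\eps\tau}2\Bigr).
\end{equation}
There is $\varrho_\eps\to0$ such that
\begin{equation}\label{ahead}
u^\eps(x,t)<\theta\quad\text{for }\varrho_\eps\le t\le T^\eps(x)-7\eps\tau.
\end{equation}
Moreover $w^\eps\to0$ uniformly in the $2r_\eps$-neighborhood of $\{t\le T^\eps(x)\}$, and $u^\eps\to0$ uniformly in $\{\varrho_\eps+r_\eps\le t\le T^\eps(x)-r_\eps\}$.
\end{lemma}

\begin{proof}
Let $t_*=2\max\dd+t_1+1$.
Let $t^*_\eps\in[t_1,t_*]$ be the supremum of all $t\le t_*$ such that every $(x,s)$ with $r_\eps\le s\le\min(t,T^\eps(x))$ is regular.
We first prove the assertions for $\hat T=\min(T^\eps,t_\eps^*)$.

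If $T^\eps(x)<t_\eps^*$, then (R1$'$) applies at $(x,T^\eps(x))$.
Dividing a shortest path into pieces, we get \eqref{lip} for $\hat T$.
By \eqref{layer}, $\hat T(x)=r_\eps$ for small $\eps$ if $u_0(x)>a$.
Such points are dense in $E$, so \eqref{lip} shows that $\hat T(x_\eps)\to0$ whenever $T(x_\eps)\to0$.
By \eqref{early},
\[
s_\eps:=\sup\{\hat T(y)\mid u^\eps(y,s)\ge\theta\text{ for some }s\in[r_\eps,2r_\eps]\}\to0.
\]

Suppose that $u^\eps(x,t)\ge\theta$ and $2r_\eps\le t\le\hat T(x)-7\eps\tau$.
By \eqref{lip}, $\hat T>t$ on $\{\dd(x,\cdot)\le3\eps\tau\}$, so (R3$'$) applies.
It gives $y$ with $u^\eps(y,t-\eps\tau)>\theta$ and, again by \eqref{lip}, $\hat T(x)\le\hat T(y)+(1-\gamma)\eps\tau$.
Thus the delay $\hat T-t$ grows by at least $\gamma\eps\tau$ when we pass from $(x,t)$ to $(y,t-\eps\tau)$.
We repeat this until the time lies in $[r_\eps,2r_\eps]$, and find $s_\eps\ge\gamma(t-2r_\eps)$.
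This proves \eqref{ahead} for $\hat T$ with $\varrho_\eps=3r_\eps+s_\eps/\gamma$.

Set $M_\eps(t)=\sup\{|w^\eps(x,s)|\mid x\in\overline\Omega,\ s\le\min(t,\hat T(x))\}$.
Consider a blow-up limit at points with $\varrho_\eps+r_\eps\le t_\eps\le\hat T(x_\eps)-r_\eps$.
By \eqref{lip}, \eqref{ahead} and (R0) it satisfies $|u|\le\theta$, and $\|\mathsf e\|_\infty\le C\limsup M_\eps(t_\eps)$.
So (R4) shows that $|u^\eps(x,t)|\le CM_\eps(t)+o(1)$ uniformly at such points.
Since $|g(u,w)|\le C(|u|+|w|)$, we get $M_\eps(t)\le C\int_0^tM_\eps+o(1)$.
Hence $M_\eps(t_*)\to0$.
In view of \eqref{lip} and $|\partial_tw^\eps|\le C$, the last two assertions hold for $\hat T$.

Consequently all points with $r_\eps\le s\le\hat T(x)+r_\eps$ are regular for small $\eps$, which forces $t_\eps^*=t_*$.
By \eqref{lip} we have $\hat T<t_*$, so $\hat T=T^\eps$.
\end{proof}

\subsection{Identification of the limit}

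\begin{proof}[Proof of Theorem \ref{huygens}]
By \eqref{lip}, any sequence $\eps\to0$ has a subsequence along which $T^\eps$ converges uniformly to a Lipschitz function $\bar T$.
It vanishes on $E$, and it is positive elsewhere by \eqref{early}.
We show that $\bar T=T$.

Let $x_\eps\to x_0\notin E$ and blow up at $(x_\eps,T^\eps(x_\eps))$.
For $y$ in the closed limit domain choose $y_\eps\to y$ with $x_\eps+\eps y_\eps\in\overline\Omega$, and set
\[
\cT(y)=\liminf_{\eps\to0}\eps^{-1}\bigl(T^\eps(x_\eps+\eps y_\eps)-T^\eps(x_\eps)\bigr).
\]
This is finite by \eqref{lip}.
We extend it evenly in the case of a half space.
By Lemma \ref{width} the limit $u$ is an entire solution with $\mathsf e=0$, and $u(y,s)\le\theta$ for $s<\cT(y)-7\tau$.
Also $u(y,\cT(y))\ge1-\theta$.
By (R1), $u$ is a front of width $8\tau$ with arrival time $\cT$.

Suppose that $\bar T$ is differentiable at $x_0\in\Omega\setminus E$, with gradient $p$.
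Take $\varphi\in C^1$ such that $\bar T-\varphi$ has a strict local maximum at $x_0$.
Choose $x_\eps\to x_0$ at which $T^\eps-\varphi$ is within $\eps$ of its supremum over a small fixed ball.
Then $\cT(y)\le p\cdot y+1$, and Theorem \ref{liouville} (ii) gives $H(x_0,p)\le1$.
So $H(x,\nabla\bar T)\le1$ almost everywhere in $\Omega$, and therefore $\bar T\le T$.

For the converse let $\epsilon_0>0$.
We construct $\varphi\in C^\infty(\overline\Omega)$ with
\[
|\varphi-T|\le\epsilon_0,\qquad H(x,\nabla\varphi)<1\ \text{ on }\overline\Omega,\qquad\nabla\varphi\cdot n=0\ \text{ on }\partial\Omega.
\]
We compose $T$ with a smooth map $\overline\Omega\to\Omega$ which is $C^1$-close to the identity, mollify, and multiply by a constant slightly less than one.
This gives $\varphi_1$ with $|\varphi_1-T|\le\epsilon_0/2$ and $H(x,\nabla\varphi_1)<1$.
Extend $n$ smoothly to $\overline\Omega$.
Take a smooth $\zeta$ with $\zeta(0)=0$, $\zeta'(0)=1$, $0\le\zeta'\le1$ and $\zeta'=0$ on $[1,\infty)$, and set
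\[
\varphi=\varphi_1+\ell\,\zeta\bigl(\operatorname{dist}(x,\partial\Omega)/\ell\bigr)\nabla\varphi_1\cdot n.
\]
Then $\nabla\varphi=\nabla\varphi_1-\zeta'(\nabla\varphi_1\cdot n)n+O(\ell)$, with no error on $\partial\Omega$.
At boundary points $H(x,\cdot)$ is convex and, by \eqref{EV}, invariant under the reflection.
So $\varphi$ has all three properties for small $\ell$.

Choose $x_\eps$ at which $T^\eps-\varphi$ is within $\eps$ of its infimum over $\overline\Omega$.
A subsequence converges to a minimum point $x_0$ of $\bar T-\varphi$.
If $x_0\notin E$, then $\cT(y)\ge p\cdot y-1$ on the limit domain, where $p=\nabla\varphi(x_0)$.
In the case of a half space $p\cdot n(x_0)=0$, so this inequality survives the reflection.
Theorem \ref{liouville} (i) gives $H(x_0,p)\ge1$, a contradiction.
Hence $x_0\in E$ and $\bar T\ge\varphi-\varphi(x_0)\ge T-2\epsilon_0$.
We have proved that $T^\eps\to T$ uniformly.

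Assertion (ii) now follows from Lemma \ref{width}.
For (i), let $x_\eps\to x_0$.
By \eqref{layer}, \eqref{early} and \eqref{ahead} we have $\liminf T^\eps_\vartheta(x_\eps)\ge T(x_0)$.
A blow-up limit at $(x_\eps,T^\eps(x_\eps))$ is an entire solution with $\mathsf e=0$ and $u(0,0)\ge1-\theta$.
By (R0), (R1) and (R4) its time translates converge to $1$.
So $u(0,s)>\vartheta$ for some $s$, and $\limsup T^\eps_\vartheta(x_\eps)\le T(x_0)$.
Finally, if $g\equiv0$, then all points with $t\ge r_\eps$ are regular.
By (R1$'$), $u^\eps\ge1-\theta$ for $t\ge T^\eps(x)+\eps\tau$, and a blow-up together with (R0) and (R4) gives (iii).
\end{proof}

\section{Motion by anisotropic mean curvature}

We prove Theorem \ref{mcf} in five steps.
After a linear change of coordinates, $Q$ is a $\delta$-symbol and $\TT$ is another flat torus.
Constants $C$ depend only on $d$.
Constants $C'$ may also depend on the torus, the energy bound and test functions.
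We set $F=-W'$ and choose $\theta,k,F_0,\beta,\Lambda,\chi$ as in Section 4.
This only requires that $F'<0$ within $5\theta$ of $0$ and $1$.

\step{Step 1 (Compactness)}

In the variables $(x/\eps,t/\eps^2)$ we can use \eqref{duhamel}.
As long as $|u^\eps-\frac12|\le\frac12+\theta$, it gives $|u^\eps-\frac12|\le(1+C\delta)(\frac12+\theta-\beta\theta/\Lambda)$.
So for small $\delta$ the solution is global and smooth, with $-\theta<u^\eps<1+\theta$.
Moreover
\[
\mathcal E_\eps(u^\eps(t))+\eps\int_0^t\!\!\int_\TT|\partial_tu^\eps|^2=\mathcal E_\eps(u_0^\eps)\le C'.
\]
As in \cite{BK}, $\int_0^{u^\eps}\sqrt{2W}$ is bounded in $L^\infty_tBV_x\cap C^{1/2}_tL^1_x$.
So along a subsequence $u^\eps\to\bar u$ in $C_{loc}([0,\infty);L^2)$, where $\bar u\in\{0,1\}$, and $\eps^{-1}W(u^\eps)dxdt$ converges to a measure $\mathfrak w$.
By the Cauchy--Schwarz inequality, the space-time gradient of $\bar u$ vanishes outside $\operatorname{supp}\mathfrak w$.

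We may also assume that there is a measure $\mathfrak m\ge0$ on $\TT\times[0,\infty)\times S^{d-1}$ such that
\[
\eps\iint u^\eps\,\mathsf A(t)u^\eps\,dxdt\to\int\mathsf a(x,t,\xi)\,d\mathfrak m
\]
for each smooth family $\mathsf A(t)$, compactly supported in $t$, of classical pseudodifferential operators of order two with principal symbol $\mathsf a$.
This is the microlocal defect measure of \cite{Ge}, \cite{Ta}.
Its construction works with $t$ as a parameter, because operators of order one contribute $O(\eps^{1/2})$ uniformly in $t$.
Let $\pi_*$ denote the projection to $(x,t)$.
The limit energy measure is $\mu=\mathfrak w+\frac12\pi_*(Q\mathfrak m)$.
It does not charge time slices.

\step{Step 2 (An integrated Modica inequality)}

\begin{lemma}\label{modica}
For each $\nu\ne0$ set $s_\nu(\xi)=\operatorname{dist}(\xi,\R\nu)$.
Then $\mu\ge\pi_*((Q-C\delta s_\nu^2)\mathfrak m)$.
\end{lemma}

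By a partition into small sets, the same inequality holds where $\nu=\nu(x,t)$ is continuous and nonzero.

\begin{proof}
We may assume that $\nu=e_d$ and that $Q$ is normalized.
Let $\eta>0$ be smooth on $\TT$.
We dilate space by $1/\eps$ and multiply Lebesgue measure on $\eps^{-1}\TT$ by $\eps^{d-1}$.
In this proof $\|\cdot\|$ is the resulting $L^2$ norm at a fixed time, and $\dot u=\eps^2\partial_tu$.
Then
\[
\|\nabla u\|+\|u(1-u)\|\le C',\quad\|1\|\le C'\eps^{-1/2},\quad\int_0^\infty\|\dot u\|^2dt\le C'\eps^2,\quad|\nabla\eta|\le C'\eps\eta.
\]
Set $\mathcal A=\|\eta\nabla'u\|$, and let $o$ denote any function of $t$ which tends to zero in $L^1_{loc}(0,\infty)$.
By \eqref{taylor} it suffices to prove
\begin{equation}\label{discrepancy}
\int\eta^2\bigl(|\nabla u|^2-2W(u)\bigr)\le C\delta\mathcal A^2+o.
\end{equation}

\emph{The companion.}
Let $\dot v-\Delta v=F_0(v)+k(u)$ with $v(\cdot,0)=1/2$, and define $z,\mathsf k,\alpha$ as in Section 4.
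With $s=t/\eps^2$, formula \eqref{duhamel} and Lemma \ref{kernel} give
\begin{equation}\label{vb}
\min(v,1-v)\ge\tfrac12e^{-\Lambda s},\qquad|\nabla v|\le C,\qquad|z|\le C\delta+e^{-\beta s}.
\end{equation}
Differentiating the equation in time and using $F_0'\le-\beta$, we get $\int_\eps^\infty\|\dot v\|^2dt\le C'\eps^2$.
So $\|\dot z\|$, $\|\dot z\|^2$, $\eps^{-1/2}\|\dot v\|$ and $\eps^{-1}\|\dot v\|^2$ are all of the type $o$.
By \eqref{taylor},
\[
\mathcal Lz:=-\Delta z+\alpha z=\sum_j\partial_jS_j-\dot z,\qquad S_j=\sum_lm_{jl}(D)\partial_lu.
\]
On $\TT$ the operator $[\eta,m_{jl}(D)]\partial_l$ has order zero.
After the dilation its norm is at most $C'\eps$, so $\|\eta S_j\|\le C\delta\mathcal A+C'\eps^{1/2}$.
Testing the equation with $\eta^2z$ gives
\begin{equation}\label{zH1}
\|\eta z\|+\|\eta\nabla z\|\le C\delta\mathcal A+C'(\eps^{1/2}+\|\dot z\|).
\end{equation}

Let $\Theta=\Theta(u,v)$ be a fixed smooth function vanishing at $(0,0)$ and $(1,1)$.
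We claim that
\begin{equation}\label{linear}
\Bigl|\int\eta^2\Theta z\Bigr|\le C\delta\mathcal A^2+o.
\end{equation}
Since $|\Theta|\le C(|u(1-u)|+|z|)$, the function $\psi=\mathcal L^{-1}\Theta$ satisfies $\|\psi\|+\|\nabla\psi\|\le C'(1+\|\dot z\|)$.
Also $|\psi|\le C$ by the maximum principle.
From $\mathcal L\partial_j\psi=\partial_j\Theta-\psi\partial_j\alpha$ we get $\|\eta\nabla'\psi\|\le C(\mathcal A+\|\eta\nabla z\|)$.
Each derivative of $\eta$ costs a factor $\eps$, so
\[
\int\eta^2\Theta z=\int\eta^2\psi\mathcal Lz+o=-\sum_j\int\eta^2S_j\partial_j\psi+o,
\]
and \eqref{linear} follows.

By Taylor's formula and \eqref{zH1}, replacing $u$ by $v$ on the left of \eqref{discrepancy} causes an error $2\int\eta^2(F(v)-\Delta v)z+O(\delta^2\mathcal A^2)+o$.
Here $F(v)-\Delta v=2F(v)+k(u)-k(v)-\dot v$.
By \eqref{linear} it is therefore enough to prove \eqref{discrepancy} with $v$ on the left.

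\emph{The phase.}
Write $v=V(r)$ with $V(r)=1/(1+e^{-r})$, and set
\[
\mathsf m=(V')^2,\quad\mathsf b=\frac{V''}{V'}=-\tanh\frac r2,\quad\mathsf y=|\nabla r|^2-1,\quad\mathsf g=\frac{\dot v-\mathsf kz}{V'(r)}.
\]
Then $|\nabla v|^2-2W(v)=\mathsf m\mathsf y$ and $\Delta r=-\mathsf b\mathsf y+\mathsf g$.
By \eqref{vb} there is a universal $r_0$ such that $\mathsf kz=0$ where $|r|>r_0$.
On that set
\[
\dot{\mathsf y}\le\Delta\mathsf y+2\mathsf b\nabla r\cdot\nabla\mathsf y+2\mathsf b'(1+\mathsf y)\mathsf y,\qquad\mathsf b'<0.
\]
Since $\mathsf y\le C$ where $|r|\le r_0$, and $r=0$ initially, the maximum principle gives $|\nabla r|\le C$.
So at each time either $|r|\ge1/\eps$ everywhere, or $|r|\le C'/\eps$ everywhere.
In the first case $\int\mathsf m|\mathsf y|$ is exponentially small.
We consider the second case, with $t\ge\eps$.

Set $\mathsf n(r)=\int_r^\infty2s\,\mathsf m(s)\,ds$.
This function is even, and $0<\mathsf n\le C(1+|r|)\mathsf m$.
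Since $\mathsf m'=2\mathsf b\mathsf m$, we have $\mathsf b\mathsf n'-\frac12\mathsf n''=\mathsf m$.
For the vector field $\mathcal X=\mathsf n(\nabla^2r\,\nabla r-\Delta r\,\nabla r)-\frac12\mathsf n'\mathsf y\nabla r$ we compute
\begin{align*}
\nabla\cdot\mathcal X&=\mathsf n|\nabla^2r|^2-\mathsf n(\Delta r)^2-\mathsf n'(1+\tfrac32\mathsf y)\Delta r-\tfrac12\mathsf n''\mathsf y(1+\mathsf y)\\
&=\mathsf m\mathsf y+\mathsf n|\nabla^2r|^2+(\mathsf m+|r\mathsf b|\mathsf m-\mathsf n\mathsf b^2)\mathsf y^2-\mathsf n'\mathsf g+(2\mathsf n\mathsf b-\tfrac32\mathsf n')\mathsf y\mathsf g-\mathsf n\mathsf g^2.
\end{align*}
For $r,s>0$ we have $\mathsf m(r+s)\le\mathsf m(r)e^{-2|\mathsf b(r)|s}$.
Hence $\mathsf n\mathsf b^2\le(|r\mathsf b|+\frac12)\mathsf m$, and the coefficient of $\mathsf y^2$ is at least $\mathsf m/2$.
In the terms with $\dot v$ we use $|\mathsf y|\le C$, $(1+|r|)V'\le C$ and $|r|\le C'/\eps$.
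In the terms with $\mathsf kz$ we use $|r|\le r_0$ and Young's inequality.
This gives
\[
\mathsf m\mathsf y+\mathsf n|\nabla^2r|^2\le\nabla\cdot\mathcal X+2rV'(r)\chi(v)\mathsf kz+Cz^2+C|\dot v|+C'\eps^{-1}\dot v^2.
\]
We multiply by $\eta^2$ and integrate.
Since $\mathsf n+|\mathsf n'|\le Cv(1-v)$,
\[
\Bigl|\int\nabla\eta^2\cdot\mathcal X\Bigr|\le\int\eta^2\mathsf n|\nabla^2r|^2+C'\eps\|1\|\,\|v(1-v)\|=\int\eta^2\mathsf n|\nabla^2r|^2+o.
\]
The other terms are at most $C\delta\mathcal A^2+o$ by \eqref{linear} and \eqref{zH1}.
\end{proof}

\step{Step 3 (A local energy inequality)}

We return to the original variables and write $u=u^\eps$.
Set $q=\frac12\nabla Q$ and $\mathbf j=iq(D)u$.
For smooth $\Psi$ let $E_\Psi=\int\Psi(\frac\eps2\nabla u\cdot\mathbf j+W(u)/\eps)\,dx$.
By the symbolic calculus and $\nabla q(\xi)\xi=q(\xi)$, both $D\cdot\Psi q(D)u$ and $q(D)\cdot\Psi Du$ equal $\Psi Q(D)u-\nabla\Psi\cdot\mathbf j$ up to an operator of order zero.
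Hence
\begin{equation}\label{energy}
\frac{d}{dt}E_\Psi=E_{\partial_t\Psi}-\eps\int\bigl(\Psi|\partial_tu|^2+\partial_tu\,\nabla\Psi\cdot\mathbf j\bigr)dx+O(\eps\|\partial_tu\|_{L^2}).
\end{equation}
For a smooth vector field $X$ we have
\[
2\int Q(D)u\,X\cdot\nabla u=\int u\,\bigl([Q(D),X\cdot\nabla]-(\nabla\cdot X)Q(D)\bigr)u.
\]
The commutator has the principal symbol $2\xi\cdot(q(\xi)\cdot\nabla)X$.
Thus \eqref{AC} gives
\begin{equation}\label{stress}
\eps\iint\partial_tu\,X\cdot\nabla u\to\int\nabla\cdot X\,d\mu-\int\xi\cdot(q(\xi)\cdot\nabla)X\,d\mathfrak m.
\end{equation}
Take $\Psi=\psi^2$ and $X=2\psi X_0$, where $\psi,X_0$ have compact support in $\TT\times[0,\infty)$ and $\operatorname{supp}\psi$ does not meet $\{\phi_0=0\}\times\{0\}$.
Then $E_\Psi(0)=0$ for small $\eps$, and
\[
-\Psi|\partial_tu|^2-\partial_tu\,(\nabla\Psi\cdot\mathbf j-X\cdot\nabla u)\le(\nabla\psi\cdot\mathbf j-X_0\cdot\nabla u)^2.
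\]
Integrating \eqref{energy} in time and using \eqref{stress}, we obtain
\begin{equation}\label{brakke}
0\le\int(\partial_t\Psi-\nabla\cdot X)\,d\mu+\int\Bigl\{\xi\cdot(q(\xi)\cdot\nabla)X+(\nabla\psi\cdot q(\xi)-X_0\cdot\xi)^2\Bigr\}d\mathfrak m.
\end{equation}
By approximation this holds for $\psi,X_0\in C^1$.

\step{Step 4 (Avoidance)}

\begin{lemma}\label{avoid}
Let $\mathcal B\subset\TT$ be an open ball, let $0\le t_1<t_2$, and let $\varphi$ be smooth on $\overline{\mathcal B}\times[t_1,t_2]$.
Assume that $\nabla\varphi\ne0$ and $\partial_t\varphi<\mathcal M\varphi$ on $\{\varphi=0\}$.
Assume that $\{\varphi\ge0\}$ does not meet $\operatorname{supp}\mu$ on $\partial\mathcal B\times[t_1,t_2]$.
At the time $t_1$, assume that it does not meet $\operatorname{supp}\mu$ if $t_1>0$, and that it does not meet $\{\phi_0=0\}$ if $t_1=0$.
Then $\mu(\{\varphi>0\})=0$.
\end{lemma}

\begin{proof}
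Let $\rho>0$ be so small that both assumptions on $\{\varphi=0\}$ hold on $\{0\le\varphi\le2\rho\}$.
Let $\mathsf h\in C^2(\R)$ be nondecreasing, equal to $s_+^3$ for $s\le\rho$, and constant for $s\ge2\rho$.
Set $\Upsilon=\mathsf h^2$, $\zeta=q(\nabla\varphi)$ and $\vartheta=e^{-Mt/2}(t_2-t)_+^2$.
We use \eqref{brakke} with $\psi=\vartheta\mathsf h(\varphi)$ and $X_0=\vartheta\mathsf h'(\varphi)\zeta$.
These are cut off near the lateral boundary, and near $t_1$ if $t_1>0$.
The cut-offs act outside $\operatorname{supp}\mu$ and do not contribute.
With $a_1=q(\xi)\cdot\nabla\varphi$ and $a_2=\zeta\cdot\xi$ we get
\begin{align*}
M\int\vartheta^2\Upsilon\,d\mu\le{}&\int\vartheta^2\bigl\{\Upsilon'(\partial_t\varphi-\nabla\cdot\zeta)-\Upsilon''Q(\nabla\varphi)\bigr\}d\mu\\
&+\int\vartheta^2\bigl\{\Upsilon''a_1a_2+(\mathsf h')^2(a_1-a_2)^2+\Upsilon'\xi\cdot(q(\xi)\cdot\nabla)\zeta\bigr\}d\mathfrak m.
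\end{align*}

We show that $\{0<\varphi\le\rho\}$ gives a nonpositive contribution for small $\rho$.
On this set $\Upsilon'=\varphi\Upsilon''/5$ and $(\mathsf h')^2=3\Upsilon''/10$.
Write $s=s_{\nabla\varphi}(\xi)$.
By Lemma \ref{modica}, $\mu=\pi_*((Q-C\delta s^2)\mathfrak m)+\mu'$ with $\mu'\ge0$.
The coefficient of $\mu'$ is negative for small $\rho$.
The coefficient of $\mathfrak m$ is $\vartheta^2\Upsilon''(I_1+\varphi I_2/5)$, where
\begin{align*}
I_1&=a_1a_2+\tfrac3{10}(a_1-a_2)^2-Q(\nabla\varphi)(Q(\xi)-C\delta s^2),\\
I_2&=(\partial_t\varphi-\nabla\cdot\zeta)(Q(\xi)-C\delta s^2)+\xi\cdot(q(\xi)\cdot\nabla)\zeta.
\end{align*}
By homogeneity, $Q(\nabla\varphi)Q(\xi)-a_1a_2$ vanishes with its $\xi$-gradient where $s=0$, and $a_1=a_2$ there.
For the symbol $|\xi|^2$ we would have $I_1=-|\nabla\varphi|^2s^2$.
Hence Taylor's formula gives $I_1\le-(1-C\delta)|\nabla\varphi|^2s^2$.
Next, $\mathcal M\varphi=\nabla\cdot\zeta-\langle\nabla^2\varphi\,\zeta,\zeta\rangle/Q(\nabla\varphi)$, so $I_2=Q(\xi)(\partial_t\varphi-\mathcal M\varphi)<0$ where $s=0$.
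By compactness $I_2\le C's^2$, with $C'$ independent of small $\rho$.
Thus $I_1+\varphi I_2/5\le0$ for small $\rho$.

The set $\{\varphi>\rho\}$ contributes at most $C_\rho\int\vartheta^2\Upsilon\,d\mu$, with $C_\rho$ independent of $M$.
Taking $M>C_\rho$ proves the lemma.
\end{proof}

\step{Step 5 (Comparison with the level set flow)}

Let $\mathcal O$ be the largest relatively open subset of $\TT\times[0,\infty)$ on which $\mu=0$ and $\bar u=1$.
For a large constant $C_1$, the function $\varphi=r^2-|x-x_0|^2-C_1(t-t_1)$ satisfies $\partial_t\varphi<\mathcal M\varphi$ for $x\ne x_0$.
We use Lemma \ref{avoid}, together with the facts that $\bar u$ is locally constant outside $\operatorname{supp}\mu$ and continuous in time.
For small $r$ this gives
\begin{equation}\label{ball}
\overline{B(x_0,r)}\times\{t_1\}\subset\mathcal O\quad\Longrightarrow\quad\{x_0\}\times[t_1,t_1+r^2/C_1)\subset\mathcal O.
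\end{equation}
For $t_1=0$ it is enough to assume that $\phi_0>0$ on the closed ball.
In particular $\{\phi_0>0\}\times\{0\}\subset\mathcal O$.

We show that the lower semicontinuous function $1_{\mathcal O}$ is a viscosity supersolution of \eqref{LS}.
For a geometric equation it suffices to use test functions with $\nabla\varphi\neq0$, or with $\nabla\varphi=0$ and $\nabla^2\varphi=0$, at the contact point \cite{BG}, \cite[Chapter 2]{G}.
Let $1_{\mathcal O}-\varphi$ have a strict local minimum zero at $(x_0,t_0)$, where $t_0>0$.
Points of $\mathcal O$ are trivial, so let $(x_0,t_0)\notin\mathcal O$.
Then all other nearby points of $\{\varphi\ge0\}$ belong to $\mathcal O$.

Suppose that $\nabla\varphi\ne0$ and $\partial_t\varphi<\mathcal M\varphi$ at $(x_0,t_0)$.
Lemma \ref{avoid} applies to $\varphi$ plus a small positive constant, on a small cylinder centered at this point.
So $\mu=0$ and $\bar u$ is constant nearby.
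The constant is one, because $\mathcal O$ accumulates at $(x_0,t_0)$.
This contradicts $(x_0,t_0)\notin\mathcal O$.
Suppose next that $\nabla\varphi=0$, $\nabla^2\varphi=0$ and $\partial_t\varphi<0$ there.
Then $\varphi>0$ on $\overline{B(x_0,r)}\times\{t_0-r^2/(2C_1)\}$ for small $r$, and \eqref{ball} gives the same contradiction.

Since \eqref{LS} is geometric, $\min(\phi,1)$ is a solution, and it is below $1_{\mathcal O}$ at $t=0$.
The comparison principle for \eqref{LS} (\cite{CGG}, \cite[Chapter 3]{G}) yields $\{\phi>0\}\subset\mathcal O$.
So $\bar u=1$ on $\{\phi>0\}$, and by continuity in time this holds almost everywhere on every time slice.
The symmetry $u\mapsto1-u$ gives $\bar u=0$ on $\{\phi<0\}$.
These values do not depend on the subsequence, and Theorem \ref{mcf} follows. \qed

\end{document}
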